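\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\def\zed{{\mathbb Z}}
\def\que{{\mathbb Q}}
\def\E{{\mathcal E}}
\def\B{{\mathcal B}}
\def\Hom{\operatorname{Hom}}
\def\ext{{\textstyle\bigwedge}}
\def\ctr{\mathbin{\lrcorner}}

\begin{document}
\title{Unsolvable problems about classical knots and 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper is about two basic questions of 3-dimensional topology: whether the group of a knot maps onto a given group, and whether one closed 3-manifold maps onto another with degree one. Gonz\'alez-Acu\~na, Gordon and Simon \cite{GGS} showed that many problems about $n$-knots and their groups are unsolvable when $n\ge3$, and contrasted this with Haken's algorithm for $n=1$. Their proofs go back to groups with unsolvable word problem. No such groups occur in dimension~3, where the word, conjugacy and homeomorphism problems are all solvable (see \cite{AFW}, \cite{Ku}). We show that unsolvability nevertheless begins with classical knots.

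\begin{thm}\label{thm:knots}
There is a polycyclic group $\Pi$ such that no algorithm decides, from a diagram of a knot $K\subset S^3$, whether $\pi_1(S^3-K)$ maps onto $\Pi$.
\end{thm}

By a theorem of Gonz\'alez-Acu\~na \cite{Gon}, a finitely generated group is a quotient of some knot group exactly when it has weight~1. Theorem~\ref{thm:knots} says that for one fixed group of weight~1 the knots which do the job cannot be recognized. This remains so among knots with a common Seifert matrix (Corollary~\ref{cor:seifert}).

A closed oriented 3-manifold $M$ \emph{1-dominates} $N$ if there is a map $M\to N$ of degree one; see \cite{Wa} for a survey of this much studied relation. Throughout the paper $N$ denotes the Heisenberg manifold, the circle bundle of Euler number~1 over the torus.

\begin{thm}\label{thm:dom}
No algorithm decides, from a triangulation of a closed oriented hyperbolic 3-manifold $M$, whether $M$ 1-dominates $N$.
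\end{thm}

Let $D(M,N)$ be the set of degrees of maps $M\to N$. The problem of describing the sets that arise as degree sets is studied in \cite{NWW} and \cite{NSTWW}. Every degree set is recursively enumerable, since simplicial maps can be listed. For squarefree degrees there is no other restriction, even with our fixed target.

\begin{thm}\label{thm:degrees}
For every recursively enumerable set $S$ of squarefree integers there is a closed oriented hyperbolic 3-manifold $M$ such that the squarefree elements of $D(M,N)$ are exactly the elements of $S$. In particular there is a single pair of closed 3-manifolds whose degree set is not recursive.
\end{thm}

All three theorems come from Hilbert's tenth problem. The idea of expressing multiplication by commutators in a nilpotent group is due to Roman'kov \cite{Rom}; see \cite{DLS} for the Heisenberg group. Remeslennikov \cite{Rem} used it to show that the epimorphism problem for nilpotent groups is unsolvable, and a related reduction is used in \cite{CKM} for extending maps in high dimensions. We also use Sullivan's realization of trilinear forms by 3-manifolds \cite{Su}, surgery arguments in the style of Turaev \cite{Tu}, and triple linking numbers of curves on a Seifert surface, as studied by Park and Powell \cite{PP}.

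There are two difficulties. A knot group has no non-cyclic nilpotent quotient, so its commutator calculus has to be carried out in the infinite cyclic cover. Also our problems contain no constants, so the equations they give are homogeneous, and something must force the solutions to be integral. We know of no earlier proof of any of the three theorems. They do not address the questions about 2-knots raised in \cite{GGS}.

Section~2 puts Diophantine equations in the form we need. Section~3 constructs $\Pi$ and proves Theorem~\ref{thm:knots}. Section~4 builds 3-manifolds whose degree sets can be written down exactly, and Section~5 deduces Theorems~\ref{thm:dom} and~\ref{thm:degrees}.

\section{Systems of equations}

\begin{defn}
A \emph{system} $\E$ in the variables $z_1,\dots,z_m$ is a finite list of equations of the forms
$$z_i=c\quad(c\in\zed),\qquad z_i+z_j=z_k,\qquad z_iz_j=z_k .$$
\end{defn}

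Any polynomial equation with integer coefficients can be turned effectively into a system by naming its subexpressions. This does not affect solvability in $\zed$ or in $\que$. So the solution of Hilbert's tenth problem \cite{Mat} can be stated as follows.

\begin{thm}[Davis--Putnam--Robinson--Matiyasevich]\label{thm:DPRM}
Every recursively enumerable subset of $\zed$ is the set of values taken by one variable on the integer solutions of some system. Consequently no algorithm decides whether a system has an integer solution.
\end{thm}

To a system $\E$ we associate a list $\B(\E)$ of integral bilinear forms in $p=(p_0,\dots,p_m)$ and $q=(q_0,\dots,q_m)$. It contains
$$p_0q_i-p_iq_0\qquad(1\le i\le m),$$
and one more form for each equation of $\E$, namely
$$(p_i-cp_0)q_0,\qquad (p_i+p_j-p_k)q_0,\qquad p_iq_j-p_kq_0$$
in the three cases above. If $z$ is a solution of $\E$, all these forms vanish at $p=q=(1,z_1,\dots,z_m)$.

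Let $R$ and $R'$ be rings of integers of number fields. A form $b=\sum b^{ij}p_iq_j$ can be evaluated at $p\in R^{m+1}$, $q\in R'^{\,m+1}$ by putting $b(p,q)=\sum b^{ij}p_i\otimes q_j\in R\otimes R'$. All tensor products are over $\zed$.

\begin{lem}\label{lem:rational}
Suppose that $p_0=1$, $q\ne0$ and $b(p,q)=0$ for all $b\in\B(\E)$. Then $(p_1,\dots,p_m)$ is an integer solution of $\E$.
\end{lem}

\begin{proof}
We have $1\otimes q_i=p_i\otimes q_0$ for all $i$, so $q_0\neq0$. Apply to the second factor a homomorphism $R'\to\zed$ which does not kill $q_0$. This shows that $p_i$ is rational, hence $p_i\in\zed$ and $q_i=p_iq_0$. Each $b(p,q)$ is therefore the integer $b(p,p)$ times $1\otimes q_0$, and so $b(p,p)=0$.
\end{proof}

\section{Quotients of knot groups}

Let $\Lambda=\zed[t,t^{-1}]$ and $R_n=\Lambda/(\Phi_n)$, where $\Phi_n$ is the $n$-th cyclotomic polynomial. Put
$$R=R_6,\quad R'=R_{35},\quad R''=R_{55},\quad S'=R\otimes R',\quad S''=R\otimes R'',$$
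with $t$ acting diagonally on tensor products. Since $6$ is prime to $35$ and $55$, we have $S'\cong R_{210}$ and $S''\cong R_{330}$. None of the five indices is a prime power, so $\Phi_n(1)=1$ and $t-1$ is a unit in each of the five rings. There is no non-zero $\Lambda$-homomorphism between two different ones.

Let $Q$ be the set of 6-tuples
$$(a,a',a'',y,c',c'')\in R\times R'\times R''\times S''\times S'\times S'' .$$
To multiply $(a,a',a'',\dots)$ by $(b,b',b'',\dots)$, add the coordinates, and then add $a\otimes b'$ to the fifth and $a\otimes b''$ to the sixth. This makes $Q$ a finitely generated nilpotent group of class~2. The last three coordinates are central, and the commutator of the two elements above has last two coordinates
\begin{equation}\label{eq:comm}
(a\otimes b'-b\otimes a',\ a\otimes b''-b\otimes a'').
\end{equation}
Thus $[Q,Q]=S'\oplus S''$ and $H_1(Q)=R\oplus R'\oplus R''\oplus S''$. Define an automorphism of $Q$ by
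$$\theta(a,a',a'',y,c',c'')=(ta,\,ta',\,ta'',\,ty,\,tc',\,t(c''+y)).$$
The group of Theorem~\ref{thm:knots} is
$$\Pi=\langle Q,s:\ sgs^{-1}=\theta(g),\ g\in Q\rangle .$$
The fifth coordinate will impose equations. The term $y$ in the last coordinate of $\theta$ will force the solutions to be integral.

\begin{lem}\label{lem:meridian}
The commutator subgroup of $\Pi$ is $Q$. Every element which generates $\Pi/Q$ is taken to $s$ by an automorphism of $\Pi$.
\end{lem}

\begin{proof}
The map $\theta-1$ is bijective on $H_1(Q)$ and on the central subgroup $[Q,Q]$. Hence every element of $Q$ has the form $g\,\theta(g)^{-1}$. This gives the first statement, and shows that every element of $Qs$ is conjugate to $s$. Let a bar denote the involution $t\mapsto t^{-1}$. The automorphism
$$J(a,a',a'',y,c',c'')=(\bar a,\bar a',\bar a'',-\bar y,\bar c',\bar c'')$$
of $Q$ satisfies $J\theta=\theta^{-1}J$. It therefore extends to an automorphism of $\Pi$ which inverts $s$.
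\end{proof}

Next we describe the modification of Seifert surfaces that we use. Write $\gamma_kG$ for the lower central series of a group $G$. Let $\Sigma_0$ be a Seifert surface of a knot, and put
$$A=H_1(S^3-\Sigma_0),\qquad P=\pi_1(S^3-\Sigma_0)/\gamma_3 .$$
Let $i_\pm:\pi_1(\Sigma_0)\to P$ be induced by the two push-offs. Linking numbers identify $H_1(\Sigma_0)$ with $\Hom(A,\zed)$. So $x\in\pi_1(\Sigma_0)$ can be contracted with $\Omega\in\ext^3A$ to give $x\ctr\Omega\in\ext^2A$. Taking commutators defines a homomorphism from $\ext^2A$ to the central subgroup $\gamma_2P$, which we write as $\omega\mapsto[\omega]$.

\begin{lem}\label{lem:bands}
Given $\Omega\in\ext^3A$, one can construct a re-embedding $\Sigma$ of $\Sigma_0$, with the same Seifert matrix, and an identification $\pi_1(S^3-\Sigma)/\gamma_3=P$ under which the push-offs of $\Sigma$ are
$$j_\pm(x)=i_\pm(x)\,[x\ctr\Omega].$$
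\end{lem}

\begin{proof}
Regard $\Sigma_0$ as a disk with bands. Let $x_k\in\pi_1(\Sigma_0)$ run over the $k$-th band and let $m_k\in A$ be the meridian of that band; these give dual bases. Let $\Omega_{ijk}$ be the coordinates of $\Omega$. A suitable product of Borromean braids is a pure braid with zero linking numbers whose $k$-th longitude is $\prod_{i<j}[m_i,m_j]^{\Omega_{ijk}}$ modulo $\gamma_3$. Choose a ball through which each band passes once, the bands being parallel there, and tie this braid into them with zero framing. Call the result $\Sigma$.

The braid conjugates each meridian by an element of $\gamma_2$, so it acts trivially on the meridians modulo $\gamma_3$. The Wirtinger presentations of the two complements therefore agree modulo $\gamma_3$. Each push-off of $x_k$ passes through the ball once, along the $k$-th strand. So it is multiplied by the $k$-th longitude, which is the central element $[x_k\ctr\Omega]$.
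\end{proof}

\begin{prop}\label{prop:knots}
From a system $\E$ one can construct a knot $K(\E)$ whose group maps onto $\Pi$ if and only if $\E$ has an integer solution. The knot has a Seifert matrix which depends only on the numbers of variables and equations of $\E$.
\end{prop}

\begin{proof}
\emph{The construction.} For each $n\in\{6,35,55,210,330\}$ there is a knot with Alexander module $R_n$ \cite{Le}. Its Seifert matrix can be reduced to a nonsingular one \cite{Tr}, which is unimodular because $\Phi_n$ is monic. Fix a Seifert surface realizing this matrix, and call its boundary $K_n$.

Let $\B(\E)=\{b_1,\dots,b_r\}$. Let $K_0$ be the connected sum of $m+1$ copies of $K_6$, $m+1$ copies of $K_{35}$, one copy of $K_{55}$, $r$ copies of $K_{210}$ and one copy of $K_{330}$. Let $\Sigma_0$ be the boundary connected sum of the corresponding surfaces. Both push-offs induce isomorphisms $H_1(\Sigma_0)\to A$, which we also denote by $i_\pm$. With $t=i_+i_-^{-1}$, the group $A$ is the Alexander module of $K_0$:
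$$A=R^{m+1}\oplus R'^{\,m+1}\oplus R''\oplus S'^{\,r}\oplus S'' .$$
Denote the standard generators of the five summands by $e_i$, $e'_i$ $(0\le i\le m)$, $e''$, $f_l$ $(1\le l\le r)$ and $f$. For $g\in A$ put $g^*=i_-^{-1}g\in\Hom(A,\zed)$. The map $g\mapsto g^*$ takes each summand isomorphically to its own dual.

Define a $\Lambda$-homomorphism $\tau:A\to\ext^2A$, zero on the first three summands, by
$$\tau(f_l)=\sum_{i,j}b_l^{ij}\,e_i\wedge e'_j,\qquad \tau(f)=e_0\wedge e''.$$
It is well defined because these elements are annihilated by $\Phi_{210}$ and $\Phi_{330}$ respectively. Choose $\zed$-bases $\{g_k\}$ and $\{h_k\}$ of $S'^{\,r}\oplus S''$ with $g_j^*(h_k)=\delta_{jk}$, and put $\Omega=\sum_k h_k\wedge\tau(g_k)$. Then, for all $g\in A$,
\begin{equation}\label{eq:tau}
g^*\ctr\Omega=\tau(g)+\text{terms of the form }h_k\wedge u .
\end{equation}
Let $\Sigma$ be the surface given by Lemma~\ref{lem:bands}, and let $K(\E)=\partial\Sigma$.

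\emph{Homomorphisms to $\Pi$.} By Lemma~\ref{lem:meridian} we need only consider homomorphisms from the group of $K(\E)$ to $\Pi$ which send a given meridian to $s$. They map $\pi_1(S^3-\Sigma)$ into $Q$. By van Kampen's theorem they correspond to the homomorphisms $\psi:P\to Q$ with
\begin{equation}\label{eq:equiv}
\psi j_+=\theta\psi j_- .
\end{equation}
Such a $\psi$ induces a $\Lambda$-homomorphism
$$(\alpha,\alpha',\alpha'',\eta):A\longrightarrow H_1(Q)=R\oplus R'\oplus R''\oplus S'' .$$
Its four components vanish outside the first, second, third and fifth summands of $A$ respectively. Since $Q$ is nilpotent, the homomorphism to $\Pi$ is onto exactly when all four components are onto. We now determine which quadruples occur.

Let $\alpha,\alpha',\alpha'',\eta$ be arbitrary $\Lambda$-homomorphisms, and put
$$p_i=\alpha(e_i),\qquad q_i=\alpha'(e_i'),\qquad w=\alpha''(e'').$$
Each of the first three coordinate axes of $Q$ is a $\theta$-invariant abelian subgroup. So we can map the group of each summand $K_6$, $K_{35}$ or $K_{55}$ of $K_0$ to $\Pi$, through its Alexander module, using $\alpha$, $\alpha'$ or $\alpha''$ and sending the meridian to $s$. Map the groups of the other summands onto $\langle s\rangle$. These maps agree on the common meridian. They give $\psi_0:P\to Q$ which induces $(\alpha,\alpha',\alpha'',0)$ and satisfies $\psi_0i_+=\theta\psi_0i_-$.

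The homomorphisms $\psi:P\to Q$ inducing $(\alpha,\alpha',\alpha'',\eta)$ are obtained by multiplying $\psi_0$ by the central homomorphism $(\eta,\kappa)$, where $\kappa:A\to[Q,Q]$ is an arbitrary additive map. All of them induce the same map $B:\ext^2A\to[Q,Q]$, namely $B(\omega)=\psi_0[\omega]$. By \eqref{eq:comm}, $B$ is $\Lambda$-linear, it kills every term $h_k\wedge u$, and
$$B\tau(f_l)=(b_l(p,q),\,0),\qquad B\tau(f)=(0,\,p_0\otimes w).$$
Let $x\in\pi_1(\Sigma)$ and let $g\in A$ be the class of $i_-(x)$. By \eqref{eq:tau} and Lemma~\ref{lem:bands},
\begin{align*}
\psi j_+(x)&=\psi_0i_+(x)\cdot\big(\eta(tg),\ \kappa(tg)+B\tau(g)\big),\\
\theta\psi j_-(x)&=\theta\psi_0i_-(x)\cdot\big(t\eta(g),\ t\kappa(g)+tB\tau(g)+(0,t\eta(g))\big).
\end{align*}
Hence \eqref{eq:equiv} is equivalent to
\begin{equation}\label{eq:cob}
\kappa(tg)-t\kappa(g)=L(g)\quad\text{for all }g\in A,
\end{equation}
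where $L(g)=(t-1)B\tau(g)+(0,t\eta(g))$.

The map $L$ is $\Lambda$-linear, and $t^{2310}$ acts trivially on $A$ and on $[Q,Q]$. Substitute $t^kg$ for $g$ in \eqref{eq:cob}, multiply by $t^{-k}$, and sum over $0\le k<2310$. The left side telescopes to zero, so $2310\,L(g)=0$ and $L=0$. Conversely, if $L=0$ we may take $\kappa=0$. Therefore $(\alpha,\alpha',\alpha'',\eta)$ occurs if and only if
\begin{equation}\label{eq:final}
b_l(p,q)=0\quad(1\le l\le r),\qquad t\,\eta(f)=(1-t)\,p_0\otimes w .
\end{equation}

\emph{Conclusion.} Suppose that $z$ is an integer solution of $\E$. Take $p=q=(1,z_1,\dots,z_m)$, $w=1$ and $\eta(f)=t^{-1}-1$. Then \eqref{eq:final} holds and all four components are onto.

Suppose conversely that there is an epimorphism. Since $\eta$ is onto, $\eta(f)$ is a unit of $S''$. By \eqref{eq:final} so is $p_0\otimes w$. Thus $(R/p_0R)\otimes R''=0$, and $p_0$ is a unit of $R$. Dividing $p$ by $p_0$ preserves the equations $b_l(p,q)=0$. Also $q\ne0$, since $\alpha'$ is onto. By Lemma~\ref{lem:rational}, $\E$ has an integer solution.
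\end{proof}

Theorem~\ref{thm:knots} follows from Proposition~\ref{prop:knots} and Theorem~\ref{thm:DPRM}. If we take a system defining a given recursively enumerable set and add the equation $z_i=c$ for the relevant variable, we get a more precise statement.

\begin{cor}\label{cor:seifert}
For every recursively enumerable set $S\subset\zed$ there is a computable family of knots, indexed by $c\in\zed$ and all having the same Seifert matrix, such that the group of the $c$-th knot maps onto $\Pi$ if and only if $c\in S$.
\end{cor}

\section{Maps to the Heisenberg manifold}

From now on all 3-manifolds are closed and oriented. The manifold $N$ is aspherical, and $H=\pi_1(N)$ is the free nilpotent group of class~2 on two generators. A map $M\to N$, followed by the projection $N\to S^1\times S^1$, determines a pair of classes $(\alpha,\beta)$ in $H^1(M;\zed)$. We call this pair its \emph{type}.

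\begin{lem}\label{lem:type}
{\rm(1)} A pair $(\alpha,\beta)$ is the type of some map if and only if $\alpha\cup\beta=0$.

{\rm(2)} Maps of the same type have the same degree.

{\rm(3)} A map $N\to N$ whose action on $H_1(N)=\zed^2$ has determinant $d$ has degree $d^2$.
\end{lem}

\begin{proof}
A map to the torus lifts to $N$ exactly when it pulls the Euler class back to zero. This is (1).

After a homotopy, two maps of the same type are smooth lifts of the same map to the torus. They then differ by the action of a map $u:M\to S^1$. Take as volume form on $N$ the product of a connection form and the area form of the torus. The two degrees differ by $\langle\alpha\cup\beta\cup[u],[M]\rangle$, which is zero by (1). This is (2).

The pull-back of our circle bundle under a linear self-map of the torus of determinant $d$ is the $d$-th power of the bundle. So this linear map is covered by a self-map of $N$ of degree $d$ on the fibers. That map has degree $d^2$, and (3) follows from (2).
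\end{proof}

\begin{lem}\label{lem:surgery}
Let $\Gamma$ be a finitely generated nilpotent group with $H_1(\Gamma)\cong\zed^n$. Any map from a possibly disconnected 3-manifold to $K(\Gamma,1)$ is bordant to a map $g:M\to K(\Gamma,1)$ such that $M$ is connected and $g$ induces an isomorphism $H_1(M)/\text{torsion}\to H_1(\Gamma)$. One can find $M$ effectively.
\end{lem}

\begin{proof}
Take the connected sum of the components, and add copies of $S^1\times S^2$ to make the map onto on fundamental groups. Suppose that $b_1(M)>n$. Then some loop has infinite order in $H_1(M)$ and maps into $[\Gamma,\Gamma]$. After multiplying it by an element of the commutator subgroup of $\pi_1(M)$, we may assume that it is trivial in $\Gamma$. Represent it by a knot and do integral surgery.

The map extends over the trace of the surgery, and the new map is still onto on fundamental groups. The meridian of the knot is rationally null-homologous in its complement, because the knot is rationally essential. So $b_1$ drops by one. Repeat until $b_1(M)=n$. Each step is effective, since $\Gamma$ has solvable word problem.
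\end{proof}

Let $V=\zed^n$ and $\mu\in\ext^3V$. Call a pair $\alpha,\beta\in V^*=\Hom(V,\zed)$ \emph{admissible} if $(\alpha\wedge\beta\wedge\gamma)(\mu)=0$ for all $\gamma\in V^*$. When a pair is understood, we write
$$\langle u,v\rangle=\alpha(u)\beta(v)-\alpha(v)\beta(u)\qquad(u,v\in V).$$

\begin{prop}\label{prop:realize}
Given $\mu$, finitely many pairs $u_i,v_i\in V$ and signs $\epsilon_i$, one can construct a hyperbolic 3-manifold $M$ with
$$D(M,N)=\Big\{\sum_i\epsilon_i\langle u_i,v_i\rangle^2:\ (\alpha,\beta)\text{ admissible}\Big\}.$$
\end{prop}

\begin{proof}
There is a 3-manifold $M_0$ with $H_1(M_0)=V$ whose triple cup product is given by $\mu$ \cite{Su}. One can take zero surgery on a link with zero linking numbers and suitable triple linking numbers; see \cite{CGO}. By Poincar\'e duality, $\alpha\cup\beta=0$ in $H^2(M_0;\zed)$ exactly when $(\alpha,\beta)$ is admissible. Put $\Gamma=\pi_1(M_0)/\gamma_3$, and let $g_0:M_0\to K(\Gamma,1)$ be the natural map. Since $H$ has class~2, Lemma~\ref{lem:type}(1) shows that each admissible pair is induced by a homomorphism $\varphi:\Gamma\to H$.

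We have no control over the degrees of maps $M_0\to N$, so we cancel them. The group $\Gamma$ is a quotient of the free nilpotent group of class~2 and rank $n$ by a subgroup of its commutator subgroup. The endomorphism of that free nilpotent group which squares each generator raises every element of the commutator subgroup to the fourth power. It therefore induces an endomorphism $\delta$ of $\Gamma$, acting as multiplication by~2 on $V$. Also choose homomorphisms $\iota_i:H\to\Gamma$ sending the two generators to lifts of $u_i$ and $v_i$. Apply Lemma~\ref{lem:surgery} to the disjoint union of
\begin{itemize}
\item[(i)] sixteen copies of $M_0$, mapped by $g_0$;
\item[(ii)] one copy of $-M_0$, mapped by $\delta g_0$;
\item[(iii)] for each $i$, a copy of $\epsilon_iN$, mapped by $\iota_i$.
\end{itemize}
We obtain $g:M\to K(\Gamma,1)$, identifying $H^1(M;\zed)$ with $V^*$.

The triple cup product of $M$ is given by the image of $[M]$ in $H_3(V)=\ext^3V$. The manifolds in (iii) contribute nothing, since their maps to $K(V,1)$ factor through a 2-torus. So this image is $16\mu-8\mu=8\mu$. Hence the type of any map $M\to N$ is admissible. Conversely each admissible pair is the type of a map $\varphi g$. By Lemma~\ref{lem:type}(2) it remains to compute $\deg(\varphi g)$, and this is a bordism invariant.

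Put $k=\deg(\varphi g_0)$. The map $\varphi\delta g_0$ has type $(2\alpha,2\beta)$. So does the composite of $\varphi g_0$ with a self-map of $N$ which doubles $H_1(N)$, and this self-map has degree $16$. Hence $\deg(\varphi\delta g_0)=16k$, and the contributions of (i) and (ii) cancel. By Lemma~\ref{lem:type}(3), $\deg(\varphi\iota_i)=\langle u_i,v_i\rangle^2$. This gives the stated formula.

Finally, by Myers \cite{My}, $M$ is homology cobordant to a hyperbolic manifold $M'$. The cobordism has the same cohomology ring as each of its ends. So the proof of Lemma~\ref{lem:type}(1) shows that every type occurring on either end is realized by a map from the whole cobordism to $N$. Thus $D(M',N)=D(M,N)$. We can find such an $M'$ by searching through triangulated 4-manifolds, because hyperbolicity of a closed 3-manifold is decidable \cite{Man}, \cite{Ku}.
\end{proof}

\section{The domination problem}

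Let $\E$ be a system in $m$ variables. Let $V_0$ be free abelian on $x_0,\dots,x_m,y_0,\dots,y_m$. Let $\omega_1,\dots,\omega_r\in\ext^2V_0$ be the elements
$$x_0\wedge x_i\quad(1\le i\le m),\qquad\sum_{i,j}b^{ij}\,x_i\wedge y_j\quad(b\in\B(\E)).$$
Form $V$ by adding new basis elements $\nu_1,\dots,\nu_r$, and put $\mu=\sum_l\nu_l\wedge\omega_l$. For a pair $(\alpha,\beta)$ write
$$d=\langle x_0,y_0\rangle,\qquad Z_i=\langle x_i,y_0\rangle .$$

\begin{lem}\label{lem:admissible}
{\rm(1)} If $(\alpha,\beta)$ is admissible, then $(d,Z_1,\dots,Z_m)$ satisfies the homogenized equations of $\E$, that is,
$$Z_i=cd,\qquad Z_i+Z_j=Z_k,\qquad Z_iZ_j=dZ_k$$
in the three cases.

{\rm(2)} If $z$ is a rational solution of $\E$ and $h$ is a common denominator of its coordinates, there is an admissible pair with $d=h^2$ and $Z_i=h^2z_i$.
\end{lem}

\begin{proof}
(1) In the definition of admissibility, take $\gamma$ to be the coordinate function of $\nu_l$. This gives $(\alpha\wedge\beta)(\omega_l)=0$ for each $l$. In particular $\langle x_0,x_i\rangle=0$ and $\langle x_0,y_j\rangle=Z_j$. The linear equations follow at once, and an equation $z_iz_j=z_k$ gives $\langle x_i,y_j\rangle=Z_k$. Now use the Pl\"ucker identity
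$$\langle x_0,y_0\rangle\langle x_i,y_j\rangle=\langle x_0,x_i\rangle\langle y_0,y_j\rangle+\langle x_0,y_j\rangle\langle x_i,y_0\rangle=Z_iZ_j .$$

(2) Put $z_0=1$ and $\alpha(x_i)=\beta(y_i)=hz_i$, and let $\alpha$ and $\beta$ vanish on the other basis elements. Then $\alpha\wedge\beta$ kills each $\omega_l$. Since $\alpha$ and $\beta$ kill each $\nu_l$, the pair is admissible.
\end{proof}

\begin{prop}\label{prop:dom}
From a system $\E$ one can construct a hyperbolic 3-manifold $M$ such that
\begin{itemize}
\item[(1)] $1\in D(M,N)$ if and only if $\E$ has an integer solution;
\item[(2)] $D(M,N)\ne\{0\}$ if and only if $\E$ has a rational solution.
\end{itemize}
\end{prop}

\begin{proof}
Apply Proposition~\ref{prop:realize} with the single pair $(x_0,y_0)$ and the sign $+1$. Then $D(M,N)$ is the set of values of $d^2$ on admissible pairs. By Lemma~\ref{lem:admissible}(1), a pair with $d\neq0$ gives the rational solution $z_i=Z_i/d$, which is integral if $d^2=1$. Lemma~\ref{lem:admissible}(2) gives the converses.
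\end{proof}

Theorem~\ref{thm:dom} follows from part (1) and Theorem~\ref{thm:DPRM}.

Gadgil \cite{Ga} proved that $M$ 1-dominates a closed oriented 3-manifold if and only if $M$ is obtained from it by surgery on a link each of whose components is an unknot. So Theorem~\ref{thm:dom} is also a statement about Dehn surgery.

\begin{cor}
No algorithm decides whether a given hyperbolic 3-manifold is obtained from $N$ by surgery on a link with unknotted components.
\end{cor}

\begin{proof}[Proof of Theorem~\ref{thm:degrees}]
Every integer has the form $z_1^2-z_2^2+z_3^2$, since every odd integer is a difference of two squares. By Theorem~\ref{thm:DPRM} there is therefore a system $\E$, containing the equations
$$z_1z_1=z_4,\qquad z_2z_2=z_5,\qquad z_3z_3=z_6,$$
such that $S$ is the set of values of $z_1^2-z_2^2+z_3^2$ on its integer solutions. Apply Proposition~\ref{prop:realize} with the pairs $(x_1,y_0)$, $(x_2,y_0)$, $(x_3,y_0)$ and the signs $+,-,+$. Then $D(M,N)$ is the set of values of
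$$\Delta=Z_1^2-Z_2^2+Z_3^2$$
on admissible pairs. It contains $S$, by Lemma~\ref{lem:admissible}(2) with $h=1$.

Conversely suppose that $\Delta$ is squarefree. We have $Z_i^2=dZ_{i+3}$ for $i=1,2,3$. A prime dividing $d$ would divide $Z_1$, $Z_2$ and $Z_3$, and its square would divide $\Delta$. Hence $d=\pm1$. Then $z_i=dZ_i$ is an integer solution of $\E$, and $\Delta=z_1^2-z_2^2+z_3^2\in S$.
\end{proof}

\subsection*{Remarks}

\begin{itemize}
\item[(1)] By Lemma~\ref{lem:type}(3), $D(M,N)$ is closed under multiplication by squares. So the word ``squarefree'' cannot be dropped from Theorem~\ref{thm:degrees}.

\item[(2)] By Proposition~\ref{prop:dom}(2), deciding whether a hyperbolic 3-manifold admits a map of non-zero degree to $N$ is at least as hard as Hilbert's tenth problem over $\que$. A negative solution of the latter is announced in the preprint \cite{OAI}. None of our theorems depends on it.

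\item[(3)] Suppose that $M$ 1-dominates $N$, and fix a triangulation of $N$. No recursive function of the number of simplices of $M$ bounds the number of barycentric subdivisions of $M$ needed to obtain a simplicial map of degree one. Otherwise a finite search would contradict Theorem~\ref{thm:dom}.
\end{itemize}

We end with some questions.
\begin{itemize}
\item[(1)] \emph{Can the group $\Pi$ of Theorem~\ref{thm:knots} be chosen to be the group of a 3-knot, or of a 2-knot?}
\item[(2)] \emph{Is 1-domination of a fixed 3-manifold decidable whenever that manifold has no Nil summand?}
\item[(3)] \emph{Is concordance of classical knots, or of classical links, undecidable?}
\end{itemize}

\end{document}
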